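\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremstar}{Theorem}
\renewcommand{\thetheoremstar}{\Alph{theoremstar}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\gF}{\mathfrak{F}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Drig}{\mathbf{D}_{\mathrm{rig}}}
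\newcommand{\Dcr}{\mathbf{D}_{\mathrm{crys}}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\img}{img}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}

\begin{document}

\title{On the parity conjecture in families and at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the validity of the parity conjecture for a symplectic
self-dual geometric $p$-adic Galois representation depends only on its
semisimplified reduction.  This holds in every rank, over every number
field, and for every prime, including $p=2$.  In particular the
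validity is constant in connected families, with no Panchishkin or
purity condition.  For $p=2$ we deduce the conjecture for residually
trivial representations and over all quadratic extensions, and we show
that the whole $2$-adic conjecture follows from the finiteness of
Tate--Shafarevich groups of Jacobians.
\end{abstract}
\tableofcontents

\section{Introduction}

The parity conjecture is the reduction modulo $2$ of the Bloch--Kato
conjecture on orders of vanishing.  Nekov\'a\v{r} \cite{N3} showed that
its validity is constant along ordinary $p$-adic families, and
Pottharst and Xiao \cite{PX} extended this to families whose
$(\vphi,\Ga)$-modules satisfy a Panchishkin condition.  In this paper
we remove that condition, together with the purity hypothesis and the
need for a family.  We then study the constant when $p=2$.

Fix a prime $p$ and a number field $F$.  Let $V$ be a representation of
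$G_F$ over a finite extension $L\subset\ov\QQ_p$ of $\Qp$, which we
enlarge freely.  We call $V$ \emph{geometric} if it is unramified
almost everywhere and de~Rham above $p$, and \emph{symplectic} if it
has a perfect alternating equivariant pairing with values in $L(1)$.
For such $V$ put, as in \cite[\S3.6]{PX},
\[
\vep(V)=(-1)^{r_2(F)\dim V/2+d^-(V)}\prod_{v\nmid\infty}\vep(WD(V_v)),
\]
where $d^-(V)$ is the sum of the negative Hodge--Tate weights at all
places above $p$.  The parity conjecture says that the sign
\[
s(V)=\vep(V)\,(-1)^{h^1_f(F,V)-h^0(F,V)}
\]
equals $1$.  (If $V$ is pure then $h^0=0$.)  Write $\ov V$ for the
semisimplified reduction of $V$ over $\ov\FF_p$, and call $V$ and $V'$
\emph{congruent} if $\ov V\cong\ov V'$.  Our first result is the
following (cf.\ Theorem~\ref{T:main}).

\begin{theoremstar}\label{T:A}
Let $p$ be any prime.  If $V$ and $V'$ are congruent geometric
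symplectic representations of $G_F$, then $s(V)=s(V')$.

In particular, in a family of representations of $G_{F,S}$ over a
connected rigid analytic space, the validity of the parity conjecture
is the same at all geometric symplectic specializations.
\end{theoremstar}

The second assertion contains \cite[Theorem~1]{PX}.  For odd $p$,
results of the first kind go back to Mazur--Rubin \cite{MR} and
Nekov\'a\v{r} \cite{NComp}.  The closest that we know are those of
Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}, for rank two and $p$
odd and totally split in $F$, and of Garai--Jha--Shekhar \cite{GJS},
under a Panchishkin condition.  The prime $2$ presents two further
difficulties.  A sign cannot be recovered from its reduction, and the
Cassels--Tate pairing need not be alternating \cite{PS}.  It is also
the prime at which Theorem~\ref{T:A} says the most (cf.\
Theorem~\ref{T:uncond}).

\begin{theoremstar}\label{T:B}
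Let $V$ be a geometric symplectic $2$-adic representation of $G_F$.

(1) If every nontrivial self-dual constituent of $\ov V$ has even
multiplicity, then the parity conjecture holds for $V$.

(2) The parity conjecture holds for $V$ over every Galois extension of
$F$ of even degree.
\end{theoremstar}

Thus the $2$-parity conjecture holds for every abelian variety $A/F$
over every quadratic extension of $F$, and over $F$ itself if
$\Gal(F(A[2])/F)$ is a $2$-group.  For elliptic curves this is due to
Kramer--Tunnell \cite{KT} and T.~and V.~Dokchitser \cite{DD2}, and
Green--Maistret \cite{GM} compared elliptic curves with isomorphic
$2$-torsion.  In higher dimension there are results under local
hypotheses by Morgan \cite{Mor} for hyperelliptic Jacobians, and by
Dokchitser--Maistret \cite{DM} and Gehrunger \cite{Geh} for surfaces.

Using Theorem~\ref{T:A} we also reduce the whole $2$-adic conjecture to
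the case of Jacobians, with the following consequence (cf.\
Theorem~\ref{T:two}).

\begin{theoremstar}\label{T:C}
Assume that the primary components of the Tate--Shafarevich groups of
Jacobians over number fields are finite.  Then the parity conjecture
holds for every geometric symplectic $2$-adic representation of every
number field.
\end{theoremstar}

The representation need not be pure, motivic or automorphic, and its
Hodge--Tate weights are arbitrary.  Finiteness of Tate--Shafarevich
groups has recently been announced by OpenAI, and it is used as an
established theorem in \cite[\S1]{Geh}.  We have not checked that work,
so we keep finiteness as an explicit hypothesis.  It enters only in
Lemma~\ref{L:jacobians}; Theorems~\ref{T:A} and~\ref{T:B} do not depend
on it.  We do not know how to prove Theorem~\ref{T:C} without it, and
for odd $p$ we do not determine the constant in Theorem~\ref{T:A} in
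general.

The idea behind Theorem~\ref{T:A} is that congruent representations
always lie in a connected family of representations of a \emph{free}
group.  We construct a presentation of $G_{\QQ,S}$ resembling a
Heegaard splitting of a $3$-manifold, and use it to extend the parity
of the Selmer rank to that family.  Selmer groups appear as
intersections of Lagrangians in Poonen--Rains \cite{PR}, and
Sawin--Wood \cite{SW} study the analogous parity for $3$-manifolds.
From \cite{DD1,DD2} we borrow two further ideas: deducing local
identities from parity results over totally real fields, and combining
relations between permutation representations at several primes.

The paper is organized as follows.  In \S\ref{S:review} we trivialize
the determinant of the cohomology of a $(\vphi,\Ga)$-module, building
on \cite{KPX} and on Nakamura's rank one case \cite{Nak}.  This takes
the place of the Panchishkin filtration.  In \S\ref{S:parity} we prove
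Theorem~\ref{T:A}, and in \S\ref{S:two} we prove Theorems~\ref{T:B}
and~\ref{T:C}.

\section{Complements on $(\vphi,\Ga)$-modules}\label{S:review}

All $(\vphi,\Ga)$-modules are for the field $\Qp$, and we keep the
conventions of \cite[\S2]{PX}.  In particular the cyclotomic character
$\chi$ has weight $-1$.  In this section, $\doteq$ means equality up to
a nonzero constant that depends only on the ranks involved.

\subsection{Definitions and generalities}

Let $D$ have rank $d$, with $\bigwedge^dD\cong\calR(\delta)$.  We write
$\det D(-1)=\delta(-1)$.  A \emph{volume element} is a basis $e$ of
$\bigwedge^dD$ with $\vphi(e)=\delta(p)e$ and
$\ga(e)=\delta(\chi(\ga))e$.  We fix a basis of $\Zp(1)$.  Then a
volume element of $D$ determines one of $D^*(1)$, and a symplectic $D$
has a canonical one, given by the Pfaffian.  A \emph{Lagrangian} in a
symplectic object $D$ is a subobject $D^+$ equal to its own orthogonal;
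then $D^-=D/D^+\cong(D^+)^*(1)$.  We write $H(Y)=Y\oplus Y^*(1)$, with
its standard symplectic form.

Let $P$ be a perfect complex over $L$ with cohomology in degrees
$0,1,2$ and a perfect symmetric pairing $P\otimes P\to L[-2]$, for
example $\RG(D)$ with $D$ symplectic.  A Lagrangian of $P$ is a
self-dual exact triangle $M\to P\to M^*[-2]$.  It determines a linear
form
\[
\om_M\colon{\det}^{-1}P\cong{\det}^{-1}M\otimes\det M\longrightarrow L.
\]
The square of $\om_M$ is the self-duality of $\det^{-1}P$, up to a sign
depending only on the Euler characteristic.  So a ratio
$\om_M/\om_{M'}$ is a sign; it is constant in connected families and
multiplicative in orthogonal sums.  For a Lagrangian subspace
$\Lambda\subset H^1(P)$, we write $\om(\Lambda)$ for the form attached
to $H^0(P)\oplus\Lambda[-1]$.

\begin{lemma}\label{L:orient}
(1) One has
$\om(\Lambda)/\om(\Lambda')=(-1)^{\dim\Lambda/(\Lambda\cap\Lambda')}$.

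(2) If $M$ is a Lagrangian with cohomology in degrees $0,1,2$, then
$\om_M=(-1)^{h^2(M)}\om(\img H^1(M))$.
\end{lemma}

\begin{proof}
The sign in (1) is the determinant of an isometry of $H^1(P)$ taking
$\Lambda$ to $\Lambda'$.

For (2), the long exact sequence decomposes the triangle into an
orthogonal sum of pieces of four types.  In type $i\in\{0,1,2\}$, $M$
is a line in degree $i$ and $P=M\oplus M^*[-2]$.  In the fourth type
$P=0$, and $M$ has one line in each of the degrees $1$ and $2$.  The
claim is trivial for types $0$ and $1$, and we must show that the other
two types give $-1$.

Consider the family with basis $a;e,f;b$ in degrees $0;1;2$, where
$(a,b)$ and $(e,f)$ are hyperbolic pairs, $da=ze$ and $df=zb$.  The
Lagrangians $\langle a,e\rangle$ and $\langle f,b\rangle$ are acyclic
for $z\ne0$, so their ratio is $1$.  At $z=0$ this ratio is the sign of
type $2$ times the sign $-1$ from (1).  Hence type $2$ gives $-1$.  The
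ratio of $\langle e,b\rangle$ to $\langle a,e\rangle$ is the sign of
type $2$ at $z=0$, and the sign of the fourth type at $z\neq0$.
\end{proof}

\subsection{Numerology of Lagrangians}

In this subsection $D$ is either a symplectic de~Rham
$(\vphi,\Ga)$-module, or a symplectic $p$-adic representation of
$G_{\QQ_\ell}$ with $\ell\ne p$.  Let $t(D)$ be the number of negative
Hodge--Tate weights.  For $\ell\neq p$ we put $t=d^-=0$, and let $\Dcr$
denote inertia invariants, with $\vphi$ the geometric Frobenius $f$.
Set
\[
\hat\vep(D)=(-1)^{d^-(D)}\vep(WD(D)).
\]
The following replaces \cite[Proposition~3.1.2]{PX}.

\begin{prop}\label{P:numerology}
Let $D^+\subset D$ be any Lagrangian, and let $\Lambda^+$ be the image
of $H^1(D^+)$ in $H^1(D)$.  Then
\[
(-1)^{\dim H^1_f(D)/(H^1_f(D)\cap\Lambda^+)}
=(-1)^{h^2(D^+)}\,\hat\vep(D)\,\det D^+(-1).
\]
\end{prop}

\begin{proof}
The exponent on the left is the rank of $H^1_f(D)\to H^1_f(D^-)$.  Put
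$Y=\coker(\Dcr(D)\to\Dcr(D^-))$.  Functorially, $H^1_f$ is the cokernel
of $\Dcr\to\Dcr\oplus\mathbf D_{\mathrm{dR}}/\mathrm{Fil}^0$, where the
first component is $1-\vphi$.  So our map has cokernel $Y/(1-\vphi)Y$,
and its rank is
\[
h^0(D^-)+t(D^-)-\dim Y^{f=1}.
\]
By duality, $h^0(D^-)=h^2(D^+)$.

Now put $Z=WD(D)^I$ and $Z^+=WD(D^+)^I$.  By \cite[\S2]{N3},
\[
\vep(WD(D))=\det WD(D^+)(-1)\cdot\det(-f\mid Z/\ker N).
\]
The form $\pr{Nx}{y}$ on $Z/\ker N$ is symmetric, nondegenerate and
$f$-invariant.  The image of $Z^+$ is isotropic, and its orthogonal
modulo itself is $Y$.  Hence the last determinant is $\det(-f\mid Y)$.
Since $f$ is orthogonal on $Y$, this equals $(-1)^{\dim Y^{f=1}}$.

Finally, $\det WD(D^+)(-1)=(-1)^{w}\det D^+(-1)$, where $w$ is the sum
of the weights $i$ of $D^+$ \cite[Lemma~3.1.1]{PX}.  The weights of
$D^-$ are the numbers $-1-i$, so $d^-(D)\equiv w+t(D^-)\pmod 2$.
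Combining these formulas gives the claim.
\end{proof}

\subsection{The determinant of cohomology}

The next theorem is a weak form of Kato's local $\vep$-conjecture.  It
asserts no interpolation property at de~Rham points.

\begin{theorem}\label{T:lambda}
To each $(\vphi,\Ga)$-module $D$ with a volume element, over a reduced
affinoid algebra $A$, one can attach a generator $\lambda(D)$ of
$\det^{-1}\RG(D)$, compatibly with base change, such that:

(1) $\lambda(D)\doteq\lambda(D')\otimes\lambda(D'')$ for an exact
sequence $0\to D'\to D\to D''\to0$ with compatible volume elements;

(2) if $A=L$, then $\pr{\lambda(D)}{\lambda(D^*(1))}\doteq\det D(-1)$
under Tate duality.
\end{theorem}

\begin{proof}
\emph{Step 1: Iwasawa cohomology.}  The identity component of the space
of characters of $\Ga$ is an open disc, with coordinate $T=\ga-1$.  We
use the following results of \cite[Theorem~3.1.1 and
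\S\S4.3--4.4]{KPX}.  The complex $[D\xrightarrow{\psi-1}D]$, in degrees
$1$ and $2$, defines a perfect complex on this disc over $A$.  Its
fiber at $T=0$ is $\RG(D)$.  Near the boundary, $1-\vphi$ identifies it
with $D^{\psi=0}[-1]$, and $D^{\psi=0}$ is a vector bundle of rank $d$
there.  So the inverse determinant of the complex is a line bundle
$\calL$ with fiber $\det^{-1}\RG(D)$ at $0$, equal to
$\bigwedge^dD^{\psi=0}$ near the boundary.

\emph{Step 2: evaluation at the origin.}  Let $\sigma$ generate $\calL$
on a closed annulus centered at $0$.  Use $\sigma$ to glue $\calL$ to
the trivial bundle on the exterior disc.  The resulting line bundle on
$\mathbf P^1_A$ is trivial along $\infty$, so it is some $\calO(k)$ on
each component of $\Max A$.  Hence there is a unique generator
$\sigma_0$ of $\calL$ on the interior disc such that
$\sigma_0=T^ku\sigma$, with $u$ a unit on the exterior disc and
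$u(\infty)=1$.  Put $[\sigma]=\sigma_0(0)$.

This operation is multiplicative, and is unchanged by shrinking the
annulus.  If $|a-1|\le\eta<1$ on the annulus, then $a$ is the product
of an interior and an exterior unit satisfying the same bound.
Therefore $|[a\sigma]/[\sigma]-1|\le\eta$.

\emph{Step 3: generators near the boundary.}  For $n\geq2$ choose
$\ga_n\in\Ga$ with $\chi(\ga_n)=\exp(p^n)=1+p^nu_n$.  The module
$D^{\psi=0}$ is induced from $(1+\pi)\vphi^n(D)$, regarded as a module
for the subgroup generated by $\ga_n$.  Under
$x\mapsto(1+\pi)\vphi^n(x)$, the operator $\ga_n-1$ corresponds to
\[
X_n=(1+\pi)^{u_n}\ga_n-1.
\]
Fix $I=[r/p^2,r]$ with $r$ small.  On $D^I$ we have $X_n\to\pi$ in
operator norm, for the Gauss norm at either boundary radius $\rho$.
Thus for large $n$ we have $\|X_n^k-\pi^k\|_\rho\le\eta_n\rho^k$ for all
$k\in\ZZ$, where $\eta_n\to0$.  In particular $a(X_n)$ is defined for
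$a\in\calR_A^I$.

Choose generators $b_i$ of the projective module $D^I$, and linear
forms $a_i$ with $x=\sum a_i(x)b_i$.  Put
$\Theta_n(x)=\sum a_i(x)(X_n)\,b_i$.  Then
$\Theta_n(ax)=a(X_n)\Theta_n(x)$ and $\Theta_n\to1$, so $\Theta_n$ is
bijective for large $n$.  (This is the method of
\cite[Theorem~3.1.1]{KPX}.)  Let $U_n$ be the annulus on which
$\ga_n-1$ has radius in the range given by $I$.  We obtain an
isomorphism
\[
\Xi_n\colon D^I\otimes_{\pi\mapsto\ga_n-1}\calO(U_n)
\xrightarrow{\ \sim\ }D^{\psi=0}|_{U_n},\qquad
x\mapsto(1+\pi)\vphi^n(\Theta_nx).
\]
For the given volume element $e$, put
$\lambda_n=\delta(p)^{-n}\,[(\bigwedge^d\Xi_n)(e)]$.

\emph{Step 4: the limit.}  Another choice of $(a_i,b_i)$ changes
$\Theta_n$ by an $\calR^I_A$-linear automorphism tending to $1$.  By
Step~2 it changes $\lambda_n$ by a factor tending to $1$.

Let $\Xi'_n$ be defined on $D^{I/p}$ by the pullback of $(a_i,b_i)$
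under $\vphi$.  Since $\ga_{n+1}=\ga_n^p$, we have
$\Xi_{n+1}(x)=\Xi'_n(\vphi x)$.  Compare $\Xi_n'$ with $\Xi_n$ over
$I\cap I/p$, and use $\vphi(e)=\delta(p)e$.  This gives
$\lambda_{n+1}/\lambda_n\to1$.  So $\lambda(D)=\lim\lambda_n$ exists,
is a generator, and is independent of choices.  It commutes with base
change.  For (1), choose $(a_i,b_i)$ adapted to a splitting of the
underlying modules; then $\Theta_n$ is block triangular.

\emph{Step 5: duality.}  Let $\kappa(D)$ be the ratio of the two sides
of (2), divided by the same ratio for $\calR^d$.  By (1), $\kappa$ is
multiplicative in exact sequences, and $\kappa(D^*(1))=\kappa(D)$.  We
must show that $\kappa=1$.

In rank one take $b_1=e$, so that $\lambda_n=[(1+\pi)e]$.  Nakamura
\cite[\S4.1]{Nak} extends $(1+\pi)^{-1}e=\delta(-1)(1+\pi)e$ to a
generator of $\calL$ on the whole disc, and defines his
$\vep$-isomorphism by it.  So $\lambda(D)$ is $\delta(-1)$ times that
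isomorphism, up to a constant.  Its compatibility with Tate duality is
part of the main theorem of \cite{Nak}, and gives $\kappa=1$.  Hence
$\kappa=1$ for trianguline modules.

On the generic fiber of the framed deformation space of any residual
representation of $G_{\Qp}$, an analytic function vanishing at all
crystalline points is zero \cite[Theorem~1.1]{BIP}.  Applying this to
$\kappa-1$ gives $\kappa=1$ for \'etale modules.

For general $D$ we follow a device of R.~Liu \cite{Liu}.  Put
$\deg D=-v_p(\delta(p))$.  By the slope filtration and duality, we may
assume that every submodule of $D$ has degree $\le0$.  If $\deg D=0$
then $D$ is \'etale.  Otherwise let $D_0\neq D$ be the largest
submodule of degree $0$.  Choose $M$ of rank one and of least positive
degree, with $H^2(D_0\otimes M^*)=0$; this can be arranged by an
unramified twist.  By the Euler characteristic formula there is an
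extension $E$ of $M$ by $D$ that remains nonsplit modulo $D_0$.  A
submodule of $E$ of positive degree would map onto $M$ with kernel
inside $D_0$, so there is none.  Since $\kappa(E)=\kappa(D)$ and
$\deg E>\deg D$, we conclude by induction.
\end{proof}

\section{The parity conjecture under congruences}\label{S:parity}

The sign $s$ is multiplicative in direct sums.  It is also invariant
under induction.  Indeed, $h^1_f$, $h^0$ and $d^-$ are invariant, while
induction to $\QQ$ multiplies the product of the finite local factors
by
\[
\prod_\ell\det(\Ind_F^\QQ1)_\ell(-1)^{\dim V/2}=(-1)^{r_2(F)\dim V/2}.
\]
So we may work over $\QQ$.

The first subsection sets up the presentations that we use.  The next
two are local, and the two after them are global.  Together they prove
Theorem~\ref{T:A} when there are Lagrangians at all finite places.  We
then remove that hypothesis with the help of Hilbert modular forms.

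Until the end of Subsection~\ref{SS:alg} we fix the following data:
\begin{itemize}
\item the field $L$, with ring of integers $\calO$ and residue field $k$;
\item a finite Galois extension $K_0/\QQ$ containing $\mu_{4p}$, with
  group $G_0$;
\item a homomorphism $\bar\rho\colon G_0\to\GSp_d(k)$ with cyclotomic
  multiplier;
\item a finite set $S$ of places containing $p$, $\infty$ and the
  primes ramified in $K_0$.
\end{itemize}
From now on $\doteq$ means equality up to a nonzero constant that does
not depend on the lift of $\bar\rho$ under consideration.

\subsection{Presentations and cup products}

Our groups will be topologically finitely generated profinite groups
with a map to $G_0$ whose kernel is pro-$p$.  Free products are taken
in this category, and each group carries a character $\chi$ pulled back
from the cyclotomic one.  Let $\Pi$ be the largest quotient of
$G_{\QQ,S}$ of this kind, and $\Pi_v$ that of $G_{\QQ_v}$.  These
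quotients have the same cohomology with $p$-primary coefficients as the
Galois groups themselves \cite[\S\S7.5, 10.4]{NSW}.  A \emph{lift} over
a complete local $\calO$-algebra $A$ is an action on $T=A^d$, through
$\GSp_d(A)$, with multiplier $\chi$ and reduction $\bar\rho$.

Call a group $\gF$ \emph{free of rank $n$} if the augmentation ideal of
$\Zp[[\gF]]$ is free of rank $n$.  After choosing a basis, the module
of cocycles is $Z^1(\gF,T)=T^n$.  Moreover $\gF$ has $p$-cohomological
dimension at most one, so its lifts are parametrized by a power series
ring $A(\gF)$ over $\calO$.  Free products of free groups are free, and
their ranks add.

Suppose that $\gF$ is free and maps onto a group $G$ with pro-$p$
kernel $N$.  The relation module $\Rel=N^{\mathrm{ab}}$ is the kernel
of the map from $\Zp[[G]]^n$ onto the augmentation ideal of $G$.  Hence
\begin{equation}\label{E:fox}
T\xrightarrow{\ \partial\ }Z^1(\gF,T)\longrightarrow\Hom_G(\Rel,T)
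\end{equation}
computes $H^i(G,T)$ for $i\le2$, and $\Ext^i(\Rel,T)=H^{i+2}(G,T)$ for
$i\ge1$.

A \emph{cycle} in a free group $\gF$ is an element
$r\in\ker(\gF\to G_0)$, with $\chi(r)=1$, on which every cocycle
$\gF\to\Zp(1)$ vanishes.  Let $T$ be a lift and $a,b\in Z^1(\gF,T)$.
Since $a\cup b$ is a coboundary, there is a continuous function $h$
with
\[
h(ww')=h(w)+\chi(w)h(w')+\pr{a(w)}{wb(w')}.
\]
It is unique up to a cocycle, so $B(a,b)=h(r)$ is a well-defined
bilinear form.  We do not assume that $r$ acts trivially on $T$.  One
has
\begin{equation}\label{E:B}
B(a,b)-B(b,a)=\pr{a(r)}{b(r)},\qquad B(\partial x,b)=-\pr{x}{b(r)}.
\end{equation}
Indeed, $h_{a,b}-h_{b,a}-\pr ab$ is a cocycle, and for $a=\partial x$
one may take $h=-\pr xb$.

Write $\ev(a)=a(r)$, and let $\Delta=\det B$ in the standard basis of
$T^n$.  It is invariant under conjugation of the lift by $\Sp_d(A)$.
Let $M\subset T^n$ be an isotropic direct summand of half rank.  Choose
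a basis $(a_i)$ of $M$, complete it by $(b_j)$ to a basis of $T^n$ of
determinant one, and put
\[
\om_M=\det B(a_i,b_j)\in A.
\]

\begin{lemma}\label{L:B}
Suppose that $\Delta$ is a unit.

(1) If $\ev(M)=0$, then $\om_M^2\doteq\Delta$.

(2) Suppose that $A=\calO$ and that $r$ acts trivially.  If $M$ and
$M'$ are stable under $\partial\circ\ev$, then
$\om_M/\om_{M'}=(-1)^{\operatorname{rank}M/(M\cap M')}$.
\end{lemma}

\begin{proof}
In (1), the two off-diagonal blocks of $B$ are transposes of each other
by \eqref{E:B}.  In (2), the operator $1+\frac12\partial\circ\ev$ is
unipotent, and the form $B((1+\frac12\partial\circ\ev)a,b)$ over $L$ is
symmetric by \eqref{E:B}.  This form gives the same numbers $\om_M$ and
$\om_{M'}$, so Lemma~\ref{L:orient}(1) applies.
\end{proof}

\begin{lemma}\label{L:local pres}
For each $v\in S$, the group $\Pi_v$ is the quotient of a free group
$\gF_v$ by the closed normal subgroup generated by a cycle $r_v$.  The
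rank $n_v$ of $\gF_v$ is $3$ for $v=p$, is $1$ for $v=\infty$, and is
$2$ otherwise.  For finite $v$ the relation module $\Rel_v$ is free on
$r_v$.  The discriminant $\Delta_v\in A(\gF_v)$ is a unit.
\end{lemma}

\begin{proof}
For $v=\infty$ take one generator $c$ and $r_\infty=c^2$.  Then
$B(a,b)=\pr{a(c)}{cb(c)}$, so $\Delta_\infty$ is a constant unit.

Let $v$ be finite, and put $\Omega_v=\Zp[[\Pi_v]]$.  The group $\Pi_v$
has $p$-cohomological dimension $2$, and $\dim H^2(\Pi_v,M)\le\dim M$
for simple $M$.  So the augmentation ideal $I_v$ has a projective
resolution $0\to\Omega_v\to P\to I_v\to0$.  The Euler characteristic
formula forces $P\cong\Omega_v^{n_v}$.  Following Gruenberg, form the
group
\[
\{(x,\ga)\in P\rtimes\Pi_v : x\mapsto\ga-1\}.
\]
Its cocycles with values in a $\Pi_v$-module $M$ are $\Hom(P,M)$.  Let
$\gF_v$ be its universal Frattini $p$-cover \cite[\S22.11]{FJ}.  This
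has $p$-cohomological dimension at most one, and the same cocycles with
simple coefficients.  Hence $\gF_v$ is free of rank $n_v$, with
relation module $\Omega_v$.  Let $r_v$ lift a generator.  It is a
cycle, by \eqref{E:fox} and the fact that $H^2(\Pi_v,\Zp(1))\cong\Zp$.

On $Z^1(\Pi_v,T)$ the form $B$ is a unit multiple of the Tate pairing.
Take $T=k^d$ and suppose that $B(a,\cdot)=0$.  Pairing with
coboundaries gives $a(r_v)=0$, and then Tate duality gives
$a=\partial x$.  By \eqref{E:B}, $x$ is orthogonal to $\img\ev$.  That
orthogonal has dimension $h^2=h^0$ and contains $H^0$.  So $x\in H^0$
and $a=0$.
\end{proof}

Suppose that a lift over $\calO$ factors through $\Pi_v$, and let
$\Lambda\subset H^1(\QQ_v,T[1/p])$ be Lagrangian.  The cocycles with
class in $\Lambda$ form an isotropic summand $M(\Lambda)$ of half rank
in $Z^1(\gF_v,T)$, by the Euler characteristic formula.  We write
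$\om_v(T)=\om_{M(H^1_f)}$, assuming $T[1/p]$ de~Rham if $v=p$.  The
number $\om_\infty(T)$ is constant, because the involutions of
multiplier $-1$ are all conjugate under $\Sp_d(\ov\QQ_p)$.

We need one more kind of cycle, which we call a \emph{handle}.

\begin{lemma}\label{L:handle}
Let $\gF$ be free on $y,t$, where $t$ is trivial in $G_0$, $\chi(t)=1$
and $\chi(y)=m$.  Then $r=yty^{-1}t^{-m}$ is a cycle, and
$\Delta\doteq q^2$ for a unit $q$ that is constant on the lifts with
$t=1$.  For those lifts, $M=\{a:a(t)=0\}$ is isotropic, it is killed by
$\ev$, and $\om_M$ is constant.
\end{lemma}

\begin{proof}
Put $u=yty^{-1}$ and $N_j=(t^j-1)/(t-1)$, a power series in $t-1$.  A
cocycle satisfies $a(r)=(1-u)a(y)+(y+uN_{-m})a(t)$.  This vanishes for
the module $\Zp(1)$, so $r$ is a cycle.  Take $h(y)=h(t)=0$ and expand
$h(r)$.  In the coordinates $(a(y),a(t))$ one finds
$B(a,b)=\pr{a}{\beta b}$, where
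\[
\beta=
\begin{pmatrix}1-u&y\\-my^{-1}u&t(N_{-m}+m)/(t-1)\end{pmatrix}
\begin{pmatrix}1&-N_{-m}\\0&1\end{pmatrix}.
\]
Therefore $\Delta\doteq\det(tN_{-m})\doteq\det N_m$.  For $t=1$ the
summand $M$ is isotropic and $\om_M\doteq\det y=m^{d/2}$.

Write $t^{(1-m)/2}N_m=\nu(t+t^{-1})$ with $\nu(w)\in\Zp[[w-2]]^\times$.
The characteristic polynomial of the symplectic matrix $t$ has the form
$x^{d/2}Q(x+x^{-1})$.  Let $q$ be the norm of $\nu$ from $A[w]/(Q)$ to
$A$.  Then $q^2=\det N_m$, and $q=m^{d/2}$ when $t=1$.
\end{proof}

\subsection{Local arguments: $\ell=p$}

\begin{prop}\label{P:p}
Suppose that $q_p\in A(\gF_p)$ satisfies $q_p^2\doteq\Delta_p$.  Then
$q_p(T)\doteq\hat\vep(D)\,\om_p(T)$ for all lifts $T$ to $\Pi_p$ over
$\calO$ such that $D=\Drig(T[1/p])$ is de~Rham and has a Lagrangian.
\end{prop}

\begin{proof}
The ring parametrizing lifts to $\Pi_p$ is an $\calO$-flat normal
domain.  This is the theorem of Pa\v{s}k\=unas--Quast
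\cite[Theorems~1.1, 1.3 and \S1.2]{PQ} for $\GSp_d$ with fixed
multiplier, and it holds for all $p$ and $\bar\rho$.  Hence its rigid
generic fiber $X$ is reduced and connected \cite[Lemma~7.3.5]{dJ}.

Over $X$ the complex $T\to T^3\to T$ of \eqref{E:fox} computes
$\RG(D)$.  The standard bases give a generator $e$ of
$\det^{-1}\RG(D)$.  Write $\lambda(D)=\mu e$ with
$\mu\in\calO(X)^\times$.  At any point of $X$, choose a Lagrangian
$\Lambda\subset H^1(D)$, extending scalars if necessary.  The
subcomplex $T\to M(\Lambda)$ represents $H^0\oplus\Lambda[-1]$, so
\[
\om(\Lambda)(\lambda(D))\doteq\mu\,\om_{M(\Lambda)}.
\]
The left side has constant square by Theorem~\ref{T:lambda}(2).  By
Lemma~\ref{L:B}(1), $(\mu q_p)^2$ is then constant.  As $X$ is
connected, $\mu q_p$ is constant.

Now let $D$ be de~Rham with Lagrangian $D^+$.  The two parts of
Theorem~\ref{T:lambda} give
$\om_{\RG(D^+)}(\lambda(D))\doteq\det D^+(-1)$.  By
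Lemma~\ref{L:orient} and Proposition~\ref{P:numerology},
\[
\om(H^1_f)=\hat\vep(D)\det D^+(-1)\,\om_{\RG(D^+)}.
\]
Hence $\mu\,\om_p(T)\doteq\hat\vep(D)$, and the claim follows.
\end{proof}

\subsection{Local arguments: $\ell\ne p$}

Here the space of lifts to $\Pi_\ell$ need not be connected, so we work
with all lifts to $\gF_\ell$.

\begin{prop}\label{P:ell}
Suppose that $q_\ell\in A(\gF_\ell)$ satisfies
$q_\ell^2\doteq\Delta_\ell$.  Then
$q_\ell(T)\doteq\hat\vep(V)\,\om_\ell(T)$ for all lifts $T$ to
$\Pi_\ell$ over $\calO$ such that $V=T[1/p]$ has a Lagrangian.
\end{prop}

\begin{proof}
We first find $z\in\gF_\ell^{\mathrm{ab}}$ with $z^2=r_\ell$ whose
image in $\Pi_\ell^{\mathrm{ab}}$ is the Artin symbol of $-1$.  Any
lift $z_1$ of that symbol has $z_1^2=r_\ell^a$ for some $a\in\Zp$.  If
$p=2$ then $a$ is odd, because the symbol is nontrivial and the
pro-$2$ part of $\gF_\ell^{\mathrm{ab}}$ is torsion-free.  So
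$z=z_1r_\ell^{(1-a)/2}$ works for all $p$.  Note that $\chi(z)=1$.

By naturality, $B(a,b)=\pr a{\beta b}$ for a fixed matrix
$\beta\in M_2(\Zp[[\gF_\ell]])$.  Let $Y$ be a representation of
$\gF_\ell$ over $L$, and consider $H(Y)$.  For $a\in Z^1(\gF_\ell,Y)$,
\eqref{E:B} gives $B(b,a)=B((1+\partial\circ\ev)a,b)$.  The operator
$1+\partial\circ\ev$ on $Z^1(\gF_\ell,Y)$ has the same determinant as
$1+\ev\circ\partial=r_\ell$ on $Y$.  Therefore
\[
\det(\beta\mid Y^2)=\det(r_\ell\mid Y)\,\det(\beta\mid Y^*(1)^2).
\]
Put $G(Y)=\det(\beta\mid Y^2)/\det(z\mid Y)$.  This is multiplicative
in exact sequences, and the last identity says that $G(Y^*(1))=G(Y)$.

If a lift $T$ to $\gF_\ell$ has a stable Lagrangian summand $T^+$, it
follows that $\Delta_\ell\doteq G(T^+)^2$.  Moreover $G(T^+)$ does not
depend on $T^+$.  Indeed, for two choices with intersection $C$, the
two quotients by $C$ are Tate dual to each other after inverting $p$.

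Pairs $(T,T^+)$ with given reduction are parametrized by a power series
ring, so $G(T^+)/q_\ell(T)$ depends only on the reduction of $T^+$.
Given two stable Lagrangians in $k^d$, lift them to $\calO^d$ in the
same relative position.  Their common stabilizer in $\Sp_d$ is smooth,
so some lift to $\gF_\ell$ preserves both.  Thus
$q_\ell(T)\doteq G(T^+)$, with one constant for all pairs.

Finally let $T$ factor through $\Pi_\ell$.  Put $V^+=T^+[1/p]$ and
$M=Z^1(\gF_\ell,T^+)$.  Then $M$ is isotropic, and
\[
G(T^+)=G(T/T^+)\doteq\om_M\,\det V^+(-1).
\]
The intersection $M\cap M(\Lambda^+)=Z^1(\Pi_\ell,T^+)$ has corank
$d/2-h^2(V^+)$ in $M$.  Lemma~\ref{L:B}(2) and
Proposition~\ref{P:numerology} now give
\[
q_\ell(T)\doteq(-1)^{h^2(V^+)}\det V^+(-1)\,\om_{M(\Lambda^+)}
=\hat\vep(V)\,\om_\ell(T).\qedhere
\]
\end{proof}

\subsection{Global data}

Choose generators $x_1,\dots,x_m$ of $\Pi$.  Let $\gF$ be the free
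product of the $\gF_v$, for $v\in S$, and the free group on the $x_i$.
It has rank $m+2|S|$ and maps onto $\Pi$.  Write $N$ for the kernel,
$\Rel=N^{\mathrm{ab}}$, $\Omega=\Zp[[\Pi]]$ and $g=m+|S|$.  The
following is our Heegaard splitting.

\begin{prop}\label{P:heegaard}
There are $y_1,\dots,y_g\in\gF$ and $t_1,\dots,t_g,u_v\in N$ such that
the $y_j$ generate $\Pi$, the $t_j$ and $r_v$ generate the
$\Omega$-module $\Rel$, and
\begin{equation}\label{E:heegaard}
\prod_{v\in S}u_vr_vu_v^{-1}\cdot
\prod_{j=1}^gy_jt_jy_j^{-1}t_j^{-\chi(y_j)}=1\qquad\text{in }\gF.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the relation in $\Rel$.}  Consider the complex
\[
C=\Big[\bigoplus_{v\in S}\Omega\otimes_{\Zp[[\Pi_v]]}\Rel_v
\longrightarrow\Rel\Big]
\]
in homological degrees $1$ and $0$.  Let $J$ be the kernel of
$\chi\colon\Omega\to\Zp$, and let $M$ be a finite $\Omega$-module.  By
Poitou--Tate duality \cite[\S8.6]{NSW}, $\Ext^i(C,M)=0$ for $i\geq2$,
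and
\[
\Ext^1(C,M)=\coker\Big(H^2(\Pi,M)\to\bigoplus_vH^2(\Pi_v,M)\Big)
\cong M/JM.
\]
Let $M$ be simple.  By Tate's formulas, $h^0-h^1+h^2$ for $\Pi$ is the
sum of the same quantities for the $\Pi_v$.  So \eqref{E:fox} gives
\[
\dim\Hom(C,M)-\dim\Ext^1(C,M)=(g-1)\dim M.
\]
In particular $\dim\Hom(C,M)\le g\dim M$, so $H_0(C)$ has $g$
generators.  Thus $C$ is quasi-isomorphic to a complex $P\to\Omega^g$
with $P$ projective, and the same count shows that $P\cong\Omega$.

Write the differential as $1\mapsto(\alpha_j)$.  The formula for
$\Ext^1$ shows that $\sum\alpha_j\Omega=J$.  Choose any $y_1,\dots,y_g$
generating $\Pi$; the $y_j-\chi(y_j)$ also generate $J$ as a right
ideal.  Since $\Omega$ is semiperfect, two surjections $\Omega^g\to J$
differ by an automorphism of $\Omega^g$.  So we may assume that
$\alpha_j=y_j-\chi(y_j)$.

A quasi-isomorphism from $[\Omega\to\Omega^g]$ to $C$ now provides
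$t_j\in\Rel$, generating $\Rel$ together with the $r_v$, and
$\mu_v\in\Omega$ with
\[
\sum_v\mu_vr_v+\sum_j\alpha_jt_j=0.
\]
The map $H^2(\Pi_v,\FF_p(1))\to\Ext^1(C,\FF_p(1))$ is onto if $v$ is
finite or $p=2$.  In these cases $\chi(\mu_v)$ is therefore a unit.
For finite $v$ we replace $r_v$ by a unit power, which does not affect
Lemma~\ref{L:local pres}, to get $\chi(\mu_v)=1$.  For $v=\infty$ we
get the same by adding a multiple of $c-1$ to $\mu_\infty$, because
$(c-1)r_\infty=0$ and $\chi(c-1)=-2$.  Now
$\mu_v-1\in\sum\alpha_j\Omega$.  After changing the $t_j$ by
combinations of the $r_v$, we may assume that all $\mu_v=1$.  Lift the
$t_j$ to $N$ and put $u_v=1$.  Then \eqref{E:heegaard} holds modulo
$[N,N]$.

\emph{Step 2: successive approximation.}  Let
$N=N_1\supset N_2\supset\cdots$ be the lower central series.  Suppose
that the left side $w$ of \eqref{E:heegaard} lies in $N_i$, with
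$i\geq2$, and work in the $\Omega$-module $E=N_i/N_{i+1}$.  Multiplying
$t_j$ by $\tau\in N_i$ adds $\alpha_j\tau$ to $w$, so we can change $w$
by any element of $JE$.  Multiplying $y_j$ or $u_v$ on the left by
$\nu\in N_{i-1}$ adds $[\nu,y_jt_jy_j^{-1}]$ or $[\nu,r_v]$
respectively.

The commutator induces an equivariant bilinear map
$N_{i-1}/N_i\times\Rel\to E$ whose image generates $E$.  For
$\ga\in\Pi$ we have
$[\nu,\ga t]\equiv\chi(\ga)[\ga^{-1}\nu,t]\pmod{JE}$.  Since the
$y_jt_jy_j^{-1}$ and $r_v$ generate $\Rel$, the changes of the second
kind cover $E/JE$.  So we can move $w$ into $N_{i+1}$.  The corrections
converge because $N$ is pro-$p$, and they preserve both generation
properties.
\end{proof}

\subsection{Global algebraic invariants}\label{SS:alg}

\begin{prop}\label{P:product}
There are units $q_\ell\in A(\gF_\ell)$, for finite $\ell\in S$, such
that $q_\ell^2\doteq\Delta_\ell$ and
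\[
(-1)^{h^1_f(\QQ,V)-h^0(\QQ,V)}\doteq
\prod_{\ell\in S\smallsetminus\{\infty\}}q_\ell(T)/\om_\ell(T)
\]
for all lifts $T$ to $\Pi$ over $\calO$ with $V=T[1/p]$ de~Rham at $p$.
\end{prop}

\begin{proof}
Let $\widetilde\gF$ be the free product of the $\gF_v$ and of $g$
handles.  Its rank is $2|S|+2g$, which is twice that of $\gF$.  Map it
to $\gF$ by conjugating $\gF_v$ by $u_v$, and by sending the generators
of the $j$th handle to $y_j$ and $t_j$.  The image maps onto $\Pi$, and
its intersection with the pro-$p$ group $N$ maps onto $\Rel$.  So the
map is surjective.  Let $w\in\widetilde\gF$ be the product of the
cycles of all the factors.  By \eqref{E:heegaard} it maps to $1$.

Let $T$ be the universal lift to $\gF$, over $A=A(\gF)$, and let $B$ be
the form on $Z^1(\widetilde\gF,T)$ attached to $w$.  By the defining
identity for $h$, the form $B$ is block triangular with respect to the
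factors.  The diagonal blocks are the forms of the factors.  The
remaining blocks involve only the values of the two cocycles on the
cycles of the factors.  In particular $\det B$ is the product of the
$\Delta_v$ and the discriminants of the handles.

The submodule $M_0=Z^1(\gF,T)$ is a direct summand of half rank.  It is
isotropic and killed by $\ev$, since $w=1$ in $\gF$.
Lemmas~\ref{L:B}(1) and~\ref{L:handle} give
\[
\om_{M_0}^2\doteq\prod_\ell\Delta_\ell\cdot\prod_jq_j^2
\qquad\text{in }A,
\]
where $q_j$ is the unit attached to the $j$th handle.  Now $A$ is a
power series ring, and the $\Delta_\ell$ involve disjoint sets of
variables.  Specializing all the other variables shows that
$\Delta_\ell\doteq q_\ell^2$ for a unit $q_\ell\in A(\gF_\ell)$.  Since
$A$ is a domain, we conclude that
\begin{equation}\label{E:factor}
\om_{M_0}\doteq\prod_\ell q_\ell\cdot\prod_jq_j.
\end{equation}

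Specialize to a lift $T$ as in the statement.  Let $M_1$ be the direct
sum of the local modules $M(H^1_f)$ and of the modules $\{a(t)=0\}$ for
the handles.  It is isotropic of half rank and killed by $\ev$, and
$\om_{M_1}\doteq\prod_\ell\om_\ell(T)$.  A cocycle in $M_0\cap M_1$
vanishes on generators of $\Rel$, so it comes from $\Pi$.  Hence
$M_0\cap M_1$ consists of the cocycles whose class lies in
$H^1_f(\QQ,V)$, and has rank $h^1_f-h^0+d$.  The $q_j$ are constant on
such lifts.  The result follows from \eqref{E:factor} and
Lemma~\ref{L:B}(2).
\end{proof}

\begin{lemma}\label{L:lattice}
After enlarging $L$, two congruent symplectic representations have
self-dual stable lattices with isometric reductions.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer.  A stable lattice $T$ that is maximal
among those with integral pairing satisfies
$\varpi T^*\subset T\subset T^*$.  Then $T+\varpi^{1/2}T^*$ is
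self-dual.  So assume that $T$ is self-dual.

Let $Y$ be a maximal isotropic submodule of $T\otimes\ov\FF_p$.  Lift a
composition series of $Y$ to an isotropic flag in $T$.  Rescale $T$ by
a cocharacter adapted to this flag, evaluated at a sufficiently high
root of $\varpi$.  We get a self-dual stable lattice with reduction
$H(Y^{\mathrm{ss}})\perp Y^\perp/Y$.  The module $Y^\perp/Y$ has no
nonzero isotropic submodule, so it is an orthogonal sum of pairwise
nonisomorphic irreducibles.  These are exactly the self-dual
constituents of $\ov V$ of odd multiplicity, and each carries a unique
form up to isometry.  Thus $\ov V$ determines the isometry class of the
new reduction.
\end{proof}

\begin{prop}\label{P:metabolic}
Let $V$ and $V'$ be congruent geometric symplectic representations of
$G_\QQ$.  Suppose that both have a Lagrangian at each prime $\ell\ne p$,
and that both $(\vphi,\Ga)$-modules at $p$ have a Lagrangian.  Then
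$s(V)=s(V')$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:lattice} we can choose $L$, $K_0$, $\bar\rho$ and $S$
so that both representations come from lifts to $\Pi$.  For each of
them, Propositions~\ref{P:product}, \ref{P:p} and~\ref{P:ell} give
$(-1)^{h^1_f-h^0}\doteq\prod_\ell\hat\vep_\ell=\vep$, with the same
constant.
\end{proof}

\subsection{Hilbert modular forms}

We now measure the obstruction to having local Lagrangians.  Identify
$\ov\QQ_p$ with $\mathbf C$.  Let $\calW_\ell$ be the $\FF_2$-vector
space with basis the irreducible Artin representations of
$G_{\QQ_\ell}$ that preserve a nondegenerate alternating form.  For $V$
geometric and symplectic over $\QQ$, let $[V]_\ell\in\calW_\ell$ record
their multiplicities in the semisimplification of $WD(V_\ell)(-1/2)$.
Put $[V]=([V]_\ell)_\ell\in\bigoplus_\ell\calW_\ell$.

If $Y$ is a maximal isotropic subobject of $WD(V_\ell)$, then
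$Y^\perp/Y$ is a multiplicity-free sum of symplectic irreducibles, and
it represents $[V]_\ell$.  So $[V]_\ell=0$ if and only if $WD(V_\ell)$
has a Lagrangian.  After enlarging $L$, such a Lagrangian gives one in
$V_\ell$ if $\ell\neq p$.  If $\ell=p$ it gives one in $\Drig(V_p)$, by
Berger's equivalence with filtered $(\vphi,N,G)$-modules
\cite[\S2.2]{PX}.

\begin{cor}\label{C:witt}
If $V$ and $V'$ are congruent and $[V]=[V']$, then $s(V)=s(V')$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{P:metabolic} to $V\oplus V'$ and $V\oplus V$.
\end{proof}

Let $F$ be a totally real field of odd degree, and $\mathbf f$ a
Hilbert newform over $F$ of parallel weight two and trivial character.
Let $U_{\mathbf f}$ be the induction to $\QQ$ of its self-dual Galois
representation.  We use local-global compatibility at all finite
places, as in \cite[\S4]{PX}.  A place where $\mathbf f$ is not
supercuspidal contributes $0$ to $[U_{\mathbf f}]$.

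\begin{prop}\label{P:hilbert}
One has $s(U_{\mathbf f})=1$.
\end{prop}

\begin{proof}
For odd $p$ this is due to Nekov\'a\v{r} \cite[Theorem~1.4]{NANT}.  Let
$p=2$.  By Friedberg--Hoffstein \cite[Theorem~B]{FH}, there is a
quadratic character $\eta$, trivial at the places dividing $2\infty$
and the level, such that $L(\mathbf f\otimes\eta,s)$ has order at most
one at the center.  Since $[F:\QQ]$ is odd, the theorem of
Kolyvagin--Logachev and Zhang \cite[Theorem~A]{Zh} shows that $h^1_f$
equals this order.  So $s(U_{\mathbf f\otimes\eta})=1$.  The
representations $U_{\mathbf f}$ and $U_{\mathbf f\otimes\eta}$ are
congruent and have the same class, so Corollary~\ref{C:witt} applies.
\end{proof}

Let $E/K$ be a quadratic extension of finite extensions of $\QQ_\ell$.
Call a character $\xi$ of $E^\times$ \emph{conjugate-symplectic} if its
restriction to $K^\times$ is the quadratic character of $E/K$.  Write
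$[\xi]\in\calW_\ell$ for the class of $\Ind_E^{\QQ_\ell}\xi$.  Let
$\calK_\ell$ be the span of the sums $[\xi]+[\xi']$, where $\xi$ and
$\xi'$ belong to the same $E/K$ and $\xi/\xi'$ has $p$-power order.

We will use Solomon's induction theorem: for a finite group $G$, some
odd multiple of the trivial character is an integer combination of
characters $\Ind_H^G1$, where $H=C\rtimes Q$ with $C$ cyclic of odd
order and $Q$ a $2$-group.

\begin{lemma}\label{L:generation}
(1) The classes $[\xi]$ span $\calW_\ell$.

(2) If $V$ and $V'$ are congruent and $\ell\ne p$, then
$[V]_\ell+[V']_\ell\in\calK_\ell$.
\end{lemma}

\begin{proof}
The semisimplification of $WD(V_\ell)(-1/2)$ is a sum of symplectic
irreducibles and pairs $Y\oplus Y^*$.  Twisting each irreducible $Y$ by
an unramified character with trivial reduction, we may assume that it
has finite image.  So both claims concern Artin representations.

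By Solomon's theorem we may replace $\QQ_\ell$ by a finite extension
$K_1$ over which the image is of the form $H=C\rtimes Q$.  Every
symplectic irreducible representation of such a group is $\Ind_E^{K_1}\xi$
with $\xi$ conjugate-symplectic \cite[Part~III]{Mar}.  Its degree is a
power of $2$, so $C$ fixes $E$.  This proves (1).  For (2) we show that
the class of a symplectic representation $X$ of $H$, modulo
$\calK_\ell$, depends only on $\ov X$.

Let $p$ be odd, and let $C_p$ be the Sylow $p$-subgroup of $C$.
Replace each $\xi$ by its prime-to-$p$ part, and each $Y$ by a
representation of $H/C_p$ with the same reduction.  This turns $X$ into
a representation of $H/C_p$, with the same reduction and the same class
modulo $\calK_\ell$.  As $H/C_p$ has order prime to $p$, the new
representation is determined by $\ov X$.

Let $p=2$, so that $\ell$ is odd.  Consider a symplectic irreducible
$\Ind_E^{K_1}\xi$, and put $\psi=\xi|_C$.  If $\psi=1$, the
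representation factors through a $2$-group and so is tame.  We may then
choose $E/K$ unramified.  The unramified quadratic character $\xi'$ of
$E^\times$ is conjugate-symplectic, and $[\xi']=0$ because
$\Ind_E^K\xi'$ is reducible.  Hence $[\xi]\in\calK_\ell$.

If $\psi\ne1$, let $E'$ and $K'$ be the fixed fields of the stabilizers
of $\psi$ and of $\{\psi,\psi^{-1}\}$.  Then $K\supset K'$ and $E=E'K$.
Extend $\psi$ to a character of $G_{E'}$ of odd order factoring through
$H$, and fix a conjugate-symplectic $\xi_\psi$ for $E'/K'$ with odd
part $\psi$.  Then $[\xi]\equiv[\xi_\psi|_{G_E}]$ modulo $\calK_\ell$.
If $K\neq K'$, induce first along a quadratic step $K/K_2$ with
$K_2\supset K'$.  The result is a sum of two conjugate-symplectic
characters with quadratic ratio, so the class lies in $\calK_\ell$.  In
either case $[\xi]\equiv[K:K']\,[\xi_\psi]$.

On the other hand, $\Ind_E^{K_1}\xi$ reduces to $[K:K']$ copies of the
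irreducible self-dual module $\Ind_{E'}^{K_1}\ov\psi$.  A pair
$Y\oplus Y^*$ contains that module an even number of times.  So the
class of $X$ modulo $\calK_\ell$ is the sum of the $[\xi_\psi]$,
weighted by the multiplicities of these modules in $\ov X$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{T:main}
Congruent geometric symplectic representations $V$ and $V'$ of $G_F$
satisfy $s(V)=s(V')$.
\end{theorem}

\begin{proof}
We may assume that $F=\QQ$.  Let $\calK\subset\bigoplus\calW_\ell$ be
the subgroup of sums $[U]+[U']$, where $U$ and $U'$ are congruent and
$s(U)=s(U')$.  It suffices to show that $[V]+[V']\in\calK$, for then
Corollary~\ref{C:witt} applies to $V\oplus U$ and $V'\oplus U'$.  By
Lemma~\ref{L:generation}(2), it is enough to prove that $\calK$
contains $\calK_\ell$ for $\ell\ne p$, and contains $\calW_p$.

Given $\xi$ for $E/K$, choose a totally real field $F_0$ of odd degree,
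a CM extension $F_1/F_0$, and a place $v$ at which this extension is
$E/K$.  Let $\mathrm U$ be the norm one torus.  The product of the
groups $\mathrm U(F_{0,w})$ over all nonsplit places $w$ is compact,
and it injects into $\mathrm U(\mathbf A_{F_0})/\mathrm U(F_0)$.  So
each of its characters extends to that quotient.

Start from any Hecke character of $F_1$ extending the quadratic
character of $F_1/F_0$, and twist it by such a character.  We obtain a
Hecke character $\Psi$ with $\Psi_v=\xi$ and archimedean components
$z/|z|$.  It defines a newform $\mathbf f$ over $F_0$ of parallel
weight two and trivial character.

Suppose that $\ell\ne p$ and that $\xi'/\xi$ has $p$-power order.  In
the same way we find a character $\theta$ of
$\mathrm U(\mathbf A_{F_0})/\mathrm U(F_0)$, equal to $\xi'/\xi$ at $v$
and trivial at all other nonsplit places.  It has finite order, and we
replace it by its $p$-primary part.  The form $\mathbf f'$ attached to
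$\Psi\theta$ is congruent to $\mathbf f$, and
$[U_{\mathbf f}]+[U_{\mathbf f'}]=[\xi]+[\xi']$.
Proposition~\ref{P:hilbert} gives $\calK_\ell\subset\calK$.

Suppose that $\ell=p$.  Choose $F_1$ split at the other places above
$p$.  At one inert place $w\nmid 2p$, choose $\Psi_w$ so that its ratio
to its conjugate is wildly ramified.  Then $\mathbf f$ is supercuspidal
at $w$ and has irreducible residual representation.  It transfers to
the totally definite quaternion algebra ramified only at $w$ among
finite places.

Consider the $\ov\FF_p$-valued automorphic forms on this algebra with
trivial central character, fixed level away from $p$, and the Hecke
eigenvalues of $\mathbf f$.  They form a nonzero smooth representation
of $\mathrm{PGL}_2(F_0\otimes\Qp)$.  So some nonzero form is fixed by a
pro-$p$ Iwahori subgroup.  By the Deligne--Serre lifting lemma, there
is an eigenform $\mathbf f'$ of that level in characteristic zero,
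congruent to $\mathbf f$.  It is cuspidal because its residual
representation is irreducible, and it is not supercuspidal at any place
above $p$.

Thus $[U_{\mathbf f}]+[U_{\mathbf f'}]\in\calK$ has component $[\xi]$
at $p$.  Its other components lie in the $\calK_\ell$ by
Lemma~\ref{L:generation}(2).  Hence $[\xi]\in\calK$, and
Lemma~\ref{L:generation}(1) gives $\calW_p\subset\calK$.
\end{proof}

The second assertion of Theorem~\ref{T:A} follows.  Indeed, in a
connected family the semisimplified reduction is constant up to Galois
conjugation of the coefficients \cite[\S3]{Ch}, and such conjugation
does not change $s$.

\numberwithin{theorem}{section}
\section{The prime $2$}\label{S:two}

Theorem~\ref{T:main} allows us to compute $s(V)$ on any convenient lift
of $\ov V$.  In this section we supply such lifts.  We begin with a
case that is valid for all $p$.

\begin{lemma}\label{L:hyperbolic}
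If $\ov V\cong Y\oplus Y^*(1)$ for some $Y$, then $s(V)=1$.
\end{lemma}

\begin{proof}
By Brauer's theorem there are Artin representations $Y_1$ and $Y_2$
with $Y\oplus\ov Y_1\cong\ov Y_2$.  Then $V\oplus H(Y_1)$ is congruent
to $H(Y_2)$.  So it suffices to treat $H(X)$ with $X$ an Artin
representation, and we may assume that $F=\QQ$.

Let $X^\pm$ be the eigenspaces of complex conjugation.  The finiteness
of class groups gives $h^1_f(X)=0$, and the unit theorem gives
$h^1_f(X^*(1))=\dim X^+-h^0(X)$.  Hence $h^1_f-h^0\equiv\dim X^+$
modulo $2$ for $H(X)$.  By reciprocity,
\[
\vep(H(X))=(-1)^{\dim X}\prod_\ell\det X_\ell(-1)
=(-1)^{\dim X+\dim X^-}=(-1)^{\dim X^+}.\qedhere
\]
\end{proof}

\begin{theorem}\label{T:uncond}
Let $p=2$.  If all nontrivial self-dual constituents of $\ov V$ have
even multiplicity, then $s(V)=1$.  For any $V$, and any Galois
extension $F'/F$ of even degree, $s(V|_{G_{F'}})=1$.
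\end{theorem}

\begin{proof}
The cyclotomic character is trivial modulo $2$.  Since $\dim V$ is
even, the first hypothesis forces the trivial constituent to have even
multiplicity as well, and Lemma~\ref{L:hyperbolic} applies.

For the second claim we may enlarge $F$ so that $F'/F$ is quadratic,
with character $\eta$.  Then $s(V|_{G_{F'}})=s(V)s(V\otimes\eta)$, and
the two factors are equal by Theorem~\ref{T:main}.
\end{proof}

Let $J$ be the Jacobian of a smooth proper curve over $F$, not
necessarily geometrically connected, on which a finite group $G$ acts.
Let $W$ be an orthogonal representation of $G$ over $\ov\QQ$.  Each
embedding $\iota\colon\ov\QQ\to\ov\QQ_p$, for each prime $p$, gives a
geometric symplectic representation
$V_\iota=(V_pJ\otimes\iota W)^G$.  We say that these are \emph{of
Jacobian type}.  The next reduction is unconditional.

\begin{prop}\label{P:reduction}
For $p=2$, every sign $s(V)$ is a product of signs of $2$-adic
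representations of Jacobian type over finite extensions of $F$.
\end{prop}

\begin{proof}
\emph{Step 1.}  Let $E/K$ be a quadratic extension of number fields,
with conjugation $c$.  Let $\psi$ be a character of $G_E$ of odd order
$n>1$ with $\psi^c=\psi^{-1}$.  We construct $V_1$ and $V_2$ of
Jacobian type over $K$ such that
\[
\ov V_1\cong\ov V_2\oplus\Ind_E^K\ov\psi\oplus1\oplus1.
\]

Let $\mu$ be the square root of $\psi$ of order $n$, so that
$\psi=\mu/\mu^c$.  Cyclic groups of odd order have generic Galois
extensions, by Saltman \cite{Sal}.  Restricting one to a line gives a
character $\mu_t$, of order dividing $n$, of the fundamental group of
an open subset of $\mathbf P^1_E$, with fibers $1$ at $t=0$ and $\mu$
at $t=1$.  Put $\mathscr G=\Ind_E^K(\mu_t/\mu_t^c)$.  This is an
orthogonal local system with dihedral monodromy on an open subset of
$\mathbf P^1_K$ containing $0$ and $1$.  Its fibers at these points are
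$\Ind_E^K1$ and $\Ind_E^K\psi$.  They differ, so $\mu_t/\mu_t^c$ is
geometrically nontrivial.

Let $\mathscr L$ be the quadratic local system attached to
$\sqrt{t(t-1)}$, which is ramified exactly at $0$ and $1$.  Let
$j\colon U\to\mathbf P^1$ be a dense open subset on which both systems
are defined.  Put
\[
V_1=H^1(\mathbf P^1_{\ov K},j_*(\mathscr G\otimes\mathscr L))(1),\qquad
V_2=H^1(\mathbf P^1_{\ov K},j_*\mathscr G)(1).
\]
These are of Jacobian type, and both sheaves have $H^0=H^2=0$.

Compare the two Euler characteristics in the Grothendieck group of
$\ov\FF_2[G_K]$-modules.  The compactly supported contributions of $U$
agree, since $\mathscr L$ has trivial reduction.  So do the stalks at
the points outside $U$ other than $0$ and $1$.  At $0$ and $1$ the
first sheaf has zero stalks, while the second has stalks $\Ind_E^K1$
and $\Ind_E^K\psi$.  This gives the claim.

\emph{Step 2.}  By Solomon's theorem and the invariance of $s$ under
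induction, we may assume that $G_F$ acts on $\ov V$ through a group
$C\rtimes Q$.  The irreducible modules of this group in characteristic
$2$ are induced from characters $\psi$ of $C$, extended to their
stabilizers.  A nontrivial one is self-dual exactly when $\psi$ is
conjugate to $\psi^{-1}$, and it then has the form
$\Ind_K^F\Ind_E^K\ov\psi$ with $E/K$ as in Step~1.

For each occurrence of such a constituent in $\ov V$, add
$\Ind_K^F(V_1\oplus V_2)$ to $V$.  The resulting representation has
sign $1$ by Theorem~\ref{T:uncond}.  So $s(V)$ is the product of the
corresponding signs $s(V_1)s(V_2)$.
\end{proof}

\begin{lemma}\label{L:jacobians}
Assume that the primary components of the Tate--Shafarevich groups of
Jacobians over number fields are finite.  Then $s(V_\iota)=1$ for all
representations of Jacobian type.
\end{lemma}

\begin{proof}
The hypothesis passes to products of Weil restrictions of Jacobians,
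and so applies to $J$.  For each finite extension $F'/F$ it gives
$h^1_f(F',V_\iota)=\dim(J(F')\otimes W)^G$.  The Weil--Deligne
representations of $V_pJ$, with their $G$-action, are independent of
$p$ at every finite place; see \cite[Exp.~IX]{SGA7} and, for the places
above $p$, \cite{CI}.  Hence the sign $s(F')=s(V_\iota|_{G_{F'}})$ is
independent of $p$ and $\iota$.

We use induction on the order of $H=\Gal(F(J[2])/F)$.  If $H$ is a
$2$-group, take $p=2$.  Then $\ov V_\iota$ is trivial, and
Theorem~\ref{T:uncond} applies.  Otherwise, by Solomon's theorem and
the inductive hypothesis, we may assume that $H=C\rtimes Q$ with
$C\neq1$.

Take $p$ dividing $|C|$.  Put $H_1=C^p\rtimes Q$, and let $H_2$ be the
kernel of the action of $H$ on $C/C^p$.  The set $H/H_1$ is $C/C^p$.
The group $Q$ fixes its origin, and $H/H_2$ acts freely on the other
points.  So in the Grothendieck group of $\ov\FF_p[H]$-modules,
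\[
\Ind_{H_1}^H1=1+a\Ind_{H_2}^H1,\qquad a=(p-1)/[H:H_2].
\]
Let $F_i$ be the fixed field of $H_i$.  Tensor with $V_\iota$ and apply
Theorem~\ref{T:main} at this prime $p$.  We get
$s(F_1)=s(F)s(F_2)^a$.  Here $s(F_1)=1$ by induction.  If $H_2\ne H$
then also $s(F_2)=1$, and if $H_2=H$ then $a$ is even.  So $s(F)=1$.
\end{proof}

\begin{theorem}\label{T:two}
Under the hypothesis of Lemma~\ref{L:jacobians}, $s(V)=1$ for every
geometric symplectic $2$-adic representation $V$ of $G_F$.
\end{theorem}

\begin{proof}
Combine Proposition~\ref{P:reduction} with Lemma~\ref{L:jacobians}.
\end{proof}

\end{document}
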